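\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\msh}{\mu sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Fuk}{Fuk}
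\DeclareMathOperator{\re}{re}
\DeclareMathOperator{\im}{im}

\title{Mirror symmetry from perverse microsheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a complex integrable system with a scaling action, we show that the wrapped Fukaya category is the derived category of perverse microsheaves on the central fiber, and that these are the modules over a twisted noncommutative crepant resolution of their own moduli space. We assume a stable polarization. The singular fibers are arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth fiber $L$ of a proper holomorphic Lagrangian fibration is a torus. Since its fundamental group is abelian, a local system on $L$ amounts to a sheaf on the space of rank one local systems:
\begin{equation}\label{torus}
loc(L)\simeq \mathrm{QCoh}\big(\Hom(\pi_1L,\mathbb{G}_m)\big).
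\end{equation}
The left side is the cocompleted wrapped Fukaya category of a neighborhood of $L$, and \eqref{torus} is the most basic case of homological mirror symmetry. The mirror can be read off from the category: it is the moduli space of simple objects for the standard $t$-structure.

On a singular fiber, local systems give way to microsheaves, and the analogues of \eqref{torus} lie much deeper. For the nilpotent cone of the Hitchin system, one arrives at a close relative of the Betti geometric Langlands correspondence \cite{BN,GR}. For homogeneous affine Springer fibers there is a conjecture of Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY1,BBMY2}. There are also results for nodal curves and Kodaira fibers \cite{BK,EL,Lek}, and for hypertoric degenerations \cite{GMW}. These concern fibers which are built from a reductive group or have an explicit description. A general integrable system has neither feature, and does not even come with a candidate mirror.

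C\^ot\'e, Kuo, Nadler and Shende \cite{CKNS} constructed a perverse $t$-structure on microsheaves. In this article we use it to construct the mirror, and prove the analogue of \eqref{torus}, for integrable systems with a scaling action. We require no section, and assume nothing about the singular fibers.

\begin{definition}
A \emph{conic integrable system} consists of a smooth connected quasi-projective complex variety $W$ of dimension $2n$, an algebraic symplectic form $\Omega$, an algebraic $\C^*$-action scaling $\Omega$ with positive weight, and a proper equivariant surjection $h:W\to B=\C^n$. We ask that $\C^*$ act linearly on $B$ with positive weights, and that the general fiber of $h$ be connected and Lagrangian.

The system is \emph{polarized} if it is given a stable complex polarization, in the sense of \cite[Sec.~3]{CKNS}, whose first Chern class is even on the general fiber.
\end{definition}

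The smooth moduli spaces of Higgs bundles and parabolic Higgs bundles in type A are of this kind (Example \ref{higgs}). Write $\Lambda=h^{-1}(0)$ for the central fiber, $[\Lambda]=\sum m_i\Lambda_i$ for its cycle, and $r=\sum m_i$. The real symplectic manifold $(W,\re\Omega)$ is Weinstein with core $\Lambda$. Fix a field $k$. By \cite{GPS3}, the wrapped Fukaya category $\Fuk(W)$, completed under cones and summands, is anti-equivalent to the category of compact objects in $\msh_\Lambda(\Lambda)$. Let $\omega_i$ be the microstalk at a general point of $\Lambda_i$, normalized as in \cite{CKNS}. We call a microsheaf $F$ \emph{perverse} if each $\omega_i(F)$ is concentrated in degree zero. Its characteristic cycle is $CC(F)=\sum\dim\omega_i(F)\,\Lambda_i$.

\begin{theorem}\label{thm1}
For any polarized conic integrable system there are an ordinary $k$-algebra $A$, idempotents $e_i\in A$, and an equivalence with the derived category
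\[
\msh_\Lambda(\Lambda)\simeq\cD(A)
\]
under which $\omega_i$ is multiplication by $e_i$, and the perverse microsheaves are the $A$-modules. The algebra $A$ is a finite module over its center, which is finitely generated. It embeds in the $r\times r$ matrices over a commutative domain, with $e_i$ of rank $m_i$.
\end{theorem}

Let $R$ be a normal Gorenstein domain. A \emph{twisted noncommutative crepant resolution} of $R$ is a finite $R$-algebra of finite global dimension which is maximal Cohen--Macaulay as a module and Azumaya in codimension one \cite{VdB2}. It is untwisted if it is the endomorphism algebra of a reflexive module.

\begin{theorem}[Mirror symmetry]\label{thm2}
Suppose $k$ is algebraically closed of characteristic zero. Let $R$ be the center of $A$, and $\cM=\Spec R$.
\begin{enumerate}
\item $\cM$ is an irreducible normal affine variety of dimension $2n$, with rational singularities and trivial canonical sheaf.
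\item $A$ is a twisted noncommutative crepant resolution of $\cM$, untwisted if $\gcd(m_i)=1$, and
\[
\Fuk(W)\simeq D^b\mathrm{Coh}(\cM,A).
\]
\item The smooth points of $\cM$ are in bijection with the simple perverse microsheaves with $CC(F)=[\Lambda]$. Over the smooth locus, $A$ is an Azumaya algebra of degree $r$.
\end{enumerate}
\end{theorem}

We keep this hypothesis on $k$ in the following two corollaries.

\begin{corollary}\label{cor1}
Every simple perverse microsheaf on $\Lambda$ has finite rank, and satisfies $CC(F)\le[\Lambda]$. Equality holds for all of them if and only if $\cM$ is smooth. In that case $\Fuk(W)\simeq D^b\mathrm{Coh}(\cM,\beta)$ for a Brauer class $\beta$ killed by $\gcd(m_i)$.
\end{corollary}

\begin{corollary}\label{cor2}
We have $SH^0(W)=R$. The symplectic cohomology $SH^*(W)$, and the wrapped Floer cohomology of any two objects of $\Fuk(W)$, are finitely generated $R$-modules.
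\end{corollary}

One should not expect a commutative resolution in general. Already for $SL_N$ Higgs bundles, the predicted mirror is an orbifold with a gerbe \cite{HT}.

\vspace{2mm}

Let us describe the proof. The algebra $A$ is the wrapped Floer cohomology of disks transverse to the $\Lambda_i$. The perverse $t$-structure shows that it vanishes in positive degrees. We take the disks to be holomorphic near $\Lambda$, and wrap by functions on $B$. The degree of a chord is then a Morse index, so the negative degrees vanish too. Next, each smooth fiber gives a representation of $A$ by $r\times r$ matrices over a completed group ring, and we show that it is faithful.

The main step is a converse, Theorem \ref{extension}: \emph{any bounded analytic family of such matrices over the smooth fibers comes from a wrapped Floer class.} It applies to the coefficients of characteristic polynomials, and so produces the center. The singular fibers are never analyzed. Instead, the size of a family of matrices is a plurisubharmonic function on $B$, and a maximum principle shows that nothing is lost along the discriminant.

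\vspace{2mm}

Several of the tools are due to others. The passage from fibers to analytic families of modules is the family Floer theory of Fukaya and Abouzaid \cite{Fuk,Abo}. That holomorphic Lagrangians bound no disks for a generic phase is an observation of Solomon and Verbitsky \cite{SV}. Shende \cite{She} used it to attach microsheaves on $\Lambda$ to smooth fibers, and we use his generation theorem to see that these are simple. The view of Floer cohomology as a sheaf on the base is developed in \cite{Var,AGV}, and in real dimension four Groman \cite{Gro} reconstructs the closed string mirror by extension across singular values. The general result closest to ours is due to Pomerleano \cite{Pom}. For affine log Calabi--Yau varieties he proves the finiteness statements of Corollary \ref{cor2}, using a normal crossings compactification. Given a maximal boundary and a homological section, he deduces that the wrapped category is a categorical crepant resolution.

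We do not identify $\cM$ with a character variety in the Hitchin case, nor construct the symplectic form which it should carry. The existence of a polarization is assumed only because \cite{GPS3} requires it. The parity condition ensures that smooth fibers are branes for the resulting orientation data.

\section{Complex integrable systems}

This section collects the geometry we need. Let $Z$ be the generator of the $\R_+$-action, scaled so that $\mathcal{L}_Z\Omega=\Omega$; we use the same letter for its image on $B$. Put $\lambda=\re\iota_Z\Omega$ and $\omega=d\lambda$. Choose an $S^1$-invariant function $\rho$ on $B$, smooth and positive away from $0$, with $Z\rho=\rho$ and $\rho(0)=0$. We write $B_t=\{\rho<t\}$ and $L_b=h^{-1}(b)$, and regard functions on $B$ as functions on $W$.

As $h$ is proper, $(W,\lambda)$ is a Liouville manifold with core $\Lambda$. It is Weinstein, since after an equivariant embedding in $\mathbb{P}^N\times B$ the field $Z$ is a multiple of the gradient of the moment map for $S^1$. Thus $\Lambda$ is isotropic, and being a fiber of $h$, it has pure dimension $n$. By scaling, so do all fibers, and $h$ is flat.

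Our sign convention is $\omega(\cdot,X_H)=dH$. Functions on $B$ Poisson commute. A real linear function $v$ on $B$ generates a complete holomorphic flow, whose time one map we call $\exp(v)$. For any smooth function $H$ on $B$, the time one flow acts on $L_b$, singular or not, by $\exp(dH_b)$.

\begin{example}\label{higgs}
Let $W$ be a moduli space of stable Higgs bundles of rank $N$ on a curve $C$, with degree prime to $N$, or of strongly parabolic Higgs bundles with generic weights. It is open in the cotangent bundle of a smooth stack, whose tangent complex gives a stable complex polarization. By Riemann--Roch, its first Chern class on the Jacobian of a smooth spectral curve is $2(N\Theta-\mathrm{Nm}^*\Theta_C)$; the parabolic structure contributes only topologically trivial line bundles. So $W$ is polarized. The same holds with fixed determinant. These examples include the Hilbert schemes of points on five elliptic surfaces \cite{Groe}.
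\end{example}

\subsection{Cocores}

We write $D=\bigsqcup D_i$ and $D'=\bigsqcup D_i'$ for the disks in the next lemma. The second copy is introduced for the sake of (iii).

\begin{lemma}\label{cocores}
After rescaling $\rho$, there are properly embedded Lagrangian disks $D_i,D_i'\subset W$, conic at infinity, with the following properties.
\begin{enumerate}
\item[(i)] $D_i$ meets $\Lambda$ once, transversally, at a smooth point lying on $\Lambda_i$. A compactly supported Hamiltonian isotopy carries $D_i$ to $D_i'$.
\item[(ii)] Over $B_3$ the disks are pairwise disjoint complex submanifolds, and $D_i,D_i'$ are finite over $B_3$ of degree $m_i$.
\item[(iii)] Let $\Delta\subset B_3$ be the set of critical values of $h$, $h|_D$ and $h|_{D'}$. The pairs $(b,v)$ such that $b\in\Delta$ and $\exp(v)$ carries a point of $D\cap L_b$ into $D'$ are covered by countably many images of manifolds of real dimension at most $2n-2$.
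\end{enumerate}
\end{lemma}

\begin{proof}
If $Z$ does not vanish identically on $\Lambda_i$, take a small piece of a level set of the moment map through a general point of $\Lambda_i$. Its flow-out is a symplectization, in which we take the linking disk of $\Lambda$ \cite[Sec.~5.3]{GPS2}. Otherwise $\Lambda_i$ is a fixed component with attracting set $T^*\Lambda_i$, and we take a general cotangent fiber. Either way we have a disk meeting $\Lambda$ as in (i).

Near the intersection point, choose holomorphic Darboux coordinates with $\Lambda=\{\xi=0\}$. The disk is given by a real generating function of $\xi$. Cutting this off near $\xi=0$, we obtain $D_i$, which is locally $\{x=0\}$. Let $D_i'$ be a small Hamiltonian perturbation which is locally $\{x=s_i\}$. Since $h$ is proper, only these holomorphic pieces lie over a small neighborhood of $0$, which we may take to be $B_3$. Their degree is their intersection number $m_i$ with $[\Lambda]$.

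For (iii), first let $b$ be a critical value of $h$. The pairs $(p,v)$ with $p\in D$ over such a point form a complex space of dimension at most $2n-1$. On the open subset where $\exp(v)p$ lies in the $j$th Darboux chart, consider the holomorphic map $x(\exp(v)p)\in\C^n$. For almost every $s_j$, its fiber has dimension at most $n-1$. Over the rest of $\Delta$, which has complex dimension at most $n-1$, the fibers $L_b$ are tori and the possible $v$ form a discrete set.
\end{proof}

Put $B^\circ=B_2\setminus\Delta$. It is connected, as $\Delta$ is a proper analytic subset. We give the disks the canonical gradings of their holomorphic parts \cite[Sec.~3]{CKNS}. On each we fix a primitive $\phi$ of $\lambda$, and we choose a constant $C$ with $|\phi|\le C/2$.

\subsection{Periods and chords}

Let $b\in B^\circ$, and let $\gamma$ be a homotopy class of paths in $L_b$ between points $p,p'$ of $D\cup D'$. Its \emph{period} is
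\[
g_\gamma(b)=\int_\gamma\lambda+\phi(p)-\phi(p').
\]
Periods add under concatenation. Continuing $\gamma$ to nearby fibers makes $g_\gamma$ a function near $b$. It is pluriharmonic, because $\lambda$ and the disks are holomorphic there up to taking real parts. There is a unique $v$ for which the path $\exp(tv)p$, $0\le t\le1$, represents $\gamma$. By Stokes' theorem,
\begin{equation}\label{period}
dg_\gamma=v,\qquad g_\gamma(b)=v(Z)+\phi(p)-\phi(p').
\end{equation}
The periods of a basis of loops are local coordinates on $B^\circ$, which we call \emph{affine}. Locally there are only finitely many $g_\gamma$ modulo affine functions.

A \emph{chord} of a smooth function $H$ on an open subset of $B$ is a time one trajectory $x$ of $X_H$ between two of our disks. It lies in a single fiber $L_b$, and we define its \emph{level} by
\begin{equation}\label{level}
\ell(x)=(ZH-H)(b)+\phi(x(0))-\phi(x(1)).
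\end{equation}
This is the negative of the usual action. Adding a constant $t$ to $H$ lowers all levels by $t$.

\begin{lemma}\label{index}
The chords of $H$ over $B^\circ$ correspond to the critical points of the functions $H-g_\gamma$. The level is the value of $g_\gamma-H$. A chord is nondegenerate when the critical point is, and then its degree is the Morse index.
\end{lemma}

\begin{proof}
The first two statements follow from \eqref{period}. The flow of $g_\gamma$ is holomorphic, so it preserves canonical gradings, and it carries the sheet through $p$ to the sheet through $p'$. It therefore identifies the chord, with its degree, with a constant chord of $H-g_\gamma$ from the latter sheet to itself. Here the linearized flow is a shear along the fiber by the Hessian. If the Hessian is nondegenerate, scaling it towards zero creates no degeneracy. For small Hamiltonians the degree is the Morse index.
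\end{proof}

We write $\gamma_x$ for the class of a chord $x$ over $B^\circ$. A \emph{Hamiltonian} will mean a smooth function on $B$ which equals $\sigma\rho$ plus a constant outside a compact set, where $\sigma>0$ avoids the closed null set of lengths of Reeb chords.

\begin{definition}
A Hamiltonian is \emph{$c$-generic} if all its chords of level at most $c$ from $D$ to $D'$, or from $D'$ to $D$, lie over $B^\circ$ and are nondegenerate.
\end{definition}

\begin{lemma}\label{generic}
Any Hamiltonian $H$ can be increased to a $c$-generic one, by an amount arbitrarily $C^2$-small on a given compact subset of $B_2$. It need not be changed on a closed ball in $B^\circ$ over which these chords are nondegenerate and interior.
\end{lemma}

\begin{proof}
Add a large convex function of $\rho$ which vanishes on the given sets, so that $ZH-H>c+C$ outside $B_2$. By \eqref{level} the chords of level at most $c$ now lie over $B_2$. Next add a small constant and a smaller linear function $v_0$, cut off outside $B_3$ and near the given ball. For almost all $v_0$ there are no chords over $\Delta$, by Lemma \ref{cocores}(iii), and those over $B^\circ$ are nondegenerate, by Sard's theorem.
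\end{proof}

\subsection{A maximum principle}

A local maximum of $g_\gamma-H$ gives a chord. The following lemma says that the same is true of a maximum approached at $\Delta$. It is the only information about singular fibers that we will use.

\begin{lemma}\label{maxprinciple}
Let $H$ be a smooth function near $b_*\in\Delta\cap B_2$, and let $t<e$ be real numbers. Let $\psi$ be a function on the complement of $\Delta$ near $b_*$, which is locally the maximum of $t$ and finitely many functions $g_\gamma-H$, with $\gamma$ running from $D$ to $D'$. Suppose that $\psi\le e$ and $\limsup_{b\to b_*}\psi(b)=e$. Then $H$ has a chord of level $e$ from $D$ to $D'$ over $b_*$.
\end{lemma}

\begin{proof}
For large $C_1$, the function $\psi+C_1|b-b_*|^2$ is plurisubharmonic off $\Delta$. Being bounded above, it extends to a plurisubharmonic function, with value $e$ at $b_*$. So the mean of the nonnegative function $e-\psi$ over the ball of radius $\delta$ about $b_*$ is at most $C_1\delta^2$.

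The tangent cone of $\Delta$ at $b_*$ is proper. Hence there is $\kappa>0$ such that, for all small $\delta$, this ball contains a closed ball of radius $2\kappa\delta$ disjoint from $\Delta$. In the concentric ball of radius $\kappa\delta$ there is a point $b'$ with $\psi(b')\ge e-C_2\delta^2$, where $C_2=C_1\kappa^{-2n}$. Maximize
\[
\psi(b)-2C_2\kappa^{-2}|b-b'|^2
\]
over $|b-b'|\le\kappa\delta$. The boundary values are at most $e-2C_2\delta^2$, so the maximum occurs at an interior point $b_\delta$, and $\psi(b_\delta)\ge e-C_2\delta^2>t$. Thus some $g_\gamma-H$ equals $\psi$ at $b_\delta$ and is at most $\psi$ nearby. It follows that $dg_\gamma-dH=O(\delta)$ at $b_\delta$.

Let $\delta\to0$ and pass to a subsequence along which the endpoints of $\gamma$ converge. The trajectories representing $\gamma$ converge to a trajectory of $dH_{b_*}$. By \eqref{period} and \eqref{level} its level is $e$.
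\end{proof}

\subsection{Almost complex structures}

The next lemma is the argument of \cite{SV}, which does not need integrability.

\begin{lemma}\label{nodisks}
For every smooth fiber $L_b$ there is an $\omega$-tame almost complex structure, of contact type at infinity, for which $L_b$ bounds no nonconstant holomorphic disk. For $b$ in a dense subset of $B^\circ$ it can be taken $\omega$-compatible.
\end{lemma}

\begin{proof}
Reduce the structure group of $(TW,\Omega)$ to the compact symplectic group. This gives a metric $g$ and almost complex structures $J_\theta$ with $g(J_\theta\cdot,\cdot)=\omega_\theta:=\re(e^{-i\theta}\Omega)$. The form $\omega_{\theta'}$ tames $J_\theta$ when $|\theta-\theta'|<\pi/2$, while $\im(e^{-i\theta}\Omega)$ vanishes on $J_\theta$-complex lines. As $\Omega(Z,X_\rho)=\rho$, for large $\rho$ we may choose the reduction to be $Z$-invariant with $J_0Z=X_\rho$. Then $g(Z,\cdot)=d\rho$, so that $J_\theta$ is of contact type for $\iota_Z\omega_\theta$.

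A nonconstant $J_\theta$-holomorphic disk on $L_b$ has $\int\Omega\in e^{i\theta}\R_{>0}$. This integral is one of the countably many periods of $\iota_Z\Omega$ on $L_b$, so there are no such disks for most $\theta\in(0,\pi/2)$. Use $J_\theta$ on a large sublevel set of $\rho$, and beyond it let the angle decrease to $0$. The no escape lemma \cite[Lem.~7.2]{AS} for $\iota_Z\omega_\theta$ confines disks to the sublevel set. Finally, $S^1$ rotates the periods, so for a general point on any circle orbit we may take $\theta=0$.
\end{proof}

\section{Floer theory over the base}

\subsection{The action filtration}\label{filtration}

We recall the standard properties of filtered Floer cohomology; see \cite{AS,Rit} and \cite[Sec.~8]{Sei}. Fix a source and a target, each either $D$ or $D'$. The complex $CF^*(H)$ is spanned by the chords. The level $\ell(z)$ of a cochain is the largest level of a chord occurring in it, with $\ell(0)=-\infty$.

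\begin{enumerate}
\item[(a)] The differential strictly lowers the level. If $a<c$ are not levels, the chords with level in $(a,c)$ span a complex, with cohomology $HF^*_{(a,c)}(H)$. For degenerate $H$ this group is defined by a small perturbation.
\item[(b)] For $H\le H'$ there is a continuation map $\kappa$, which does not raise the level. The colimit of the $HF^*(H)$ is the wrapped Floer cohomology $HW^*$. Suppose that $H=H'$ near $b$, and $H<H'$ along all chords of $H$ not over $b$. If $y$ is a nondegenerate chord over $b$ and $\ell(z)\le\ell(y)$, then $y$ has the same coefficient in $z$ and in $\kappa z$. Indeed only the constant strip has zero energy.
\item[(c)] There are products $CF^*(H)\otimes CF^*(H')\to CF^*(H+H')$, inducing composition in $HW^*$. Since $H$ and $H'$ commute, they can be defined with zero curvature, and so $\ell(zz')\le\ell(z)+\ell(z')$.
\item[(d)] Consider a monotone family of $c$-generic Hamiltonians, fixed outside a compact set, for which $c$ is never a level. The continuation maps on $HF^*_{(0,c)}$ are isomorphisms, except when chords cross level $0$. Across such a time, continuation is the quotient by the subcomplex spanned by the crossing chords.
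\end{enumerate}

We will work with cochains which are closed only up to a given precision.

\begin{definition}
A \emph{principal part} of \emph{height} $c$ is a pair $(H,z)$ with $z\in HF^0_{(0,c)}(H)$.
\end{definition}

A degree zero cochain for $H$ with $\ell(z)<c$ and $\ell(dz)<t$ gives a principal part $(H+t,z)$ of height $c-t$. We may always increase the height, or increase $H$ by continuation, and we do so by tiny amounts without comment in order to avoid levels and critical slopes. Two principal parts are added after continuation to a common Hamiltonian. By (c), the product of principal parts $(H,z)$ and $(H',z')$ of heights $c,c'$ is a principal part
\begin{equation}\label{product}
\big(H+H'+\max(c,c'),\ zz'\big)\quad\text{of height }\min(c,c').
\end{equation}

\subsection{Smooth fibers}

For $b\in B^\circ$, let $M_b$ be the ring of formal series $X=\sum n_\gamma\gamma$, with $n_\gamma\in k$, in the path classes between points of $(D\cup D')\cap L_b$. We require that for each $t$ only finitely many terms have $g_\gamma(b)>t$. Multiplication is concatenation. We call $g_\gamma(b)$ the \emph{order} of $\gamma$, write $|X|$ for the largest order of a term of $X$, and say that $X\equiv Y\bmod t$ if $|X-Y|\le t$.

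Let $N_b$ be the analogous completion of $k[\pi_1L_b]$. It is a commutative domain, as one sees on leading terms. The ring $M_b$ has four blocks, according to source and target, and $M_b(D,D)\cong\Mat_r(N_b)$.

A \emph{datum} at $b$ consists of an almost complex structure $J$ as in Lemma \ref{nodisks}, a generic path of tame almost complex structures starting at $J$ for each disk, and a relative spin structure on $L_b$. The last exists by the parity hypothesis.

\begin{proposition}\label{fibers}
A datum at $b$ assigns to each principal part $(H,z)$ an element $\Phi_b(z)\in M_b$, well defined modulo $H(b)$, with the following properties.
\begin{enumerate}
\item If $z$ has height $c$, then $|\Phi_b(z)|\le H(b)+c$. The assignment respects sums, continuation maps and products. It induces unital homomorphisms $\Phi_b:HW^0\to M_b$.
\item Let $H$ be $c$-generic, and let $z$ run between $D$ and $D'$, with level $\ell\in(0,c)$. The part of $\Phi_b(z)$ of order at least $H(b)+\ell$ is $\sum\pm z_x\gamma_x$. Here $x$ runs over the chords of level $\ell$ lying over $b$, and $z_x$ is the coefficient of $x$ in $z$.
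\item A datum at $b_0$ can be transported to all nearby points $b$. For each principal part or wrapped Floer class $z$, there is a single formal series which lies in $M_b$, and represents $\Phi_b(z)$ for the transported datum, for all $b$ close enough to $b_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be a disk with three boundary punctures. Label its sides by $L_b$, the source and the target. Choose a function $\tau$ on $S$ which is $0$ on the source side and $1$ on the target side, is the strip coordinate on the end between them, and is constant on the other two ends. We count solutions of
\begin{equation}\label{triangle}
(du-X_H\otimes d\tau)^{0,1}=0,
\end{equation}
with a domain dependent almost complex structure equal to $J$ along the $L_b$ side. The inhomogeneous term comes from $(H-H(b))\,d\tau$, which vanishes on the boundary conditions and has no curvature. A solution asymptotic to the chord $x$, whose $L_b$ side has class $\gamma$, thus has energy
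\begin{equation}\label{energy}
E=\ell(x)+H(b)-g_\gamma(b).
\end{equation}
Solutions stay in a compact set by \cite[Lem.~7.2]{AS}, and there are no bubbles. So counting rigid solutions attaches an element of $M_b$ to each chord of degree zero.

Transverse complex Lagrangians always meet in the same degree, so the Floer complexes of $L_b$ with the disks have no differential. Hence in one-parameter moduli spaces, strips break off only at chord ends. Changing the auxiliary choices changes the count for $z$ by a count of solutions with input $dz$, and by \eqref{energy} these have order less than $H(b)$. The usual cobordisms for continuation maps, products and units, with the same energy identity, give (1).

We will need to know that the count is unchanged modulo $H(b)$ if the inhomogeneous term is altered by a term of size $\epsilon\ll1$, compactly supported in $S\times W$ but not necessarily Hamiltonian. Such a term changes the right side of \eqref{energy} by $O(\epsilon(1+E))$. So the moduli spaces with $g_\gamma(b)$ bounded below remain compact, and the cobordism contributes terms of order at most $\ell(dz)+H(b)+O(\epsilon)$. This is less than $H(b)$ for small $\epsilon$, and if $dz=0$ there is no contribution at all.

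For (2), a solution of zero energy is of the form $x\circ\tau$, with $x$ a chord over $b$. The linearized operator has no kernel, by the energy identity for the linear problem. If $x$ has degree zero the index is zero, so this solution is regular and contributes $\pm\gamma_x$. By Gromov compactness, all other solutions with input in $z$ have energy bounded away from zero. Both facts survive the small perturbation needed for transversality.

Statement (3) is Fukaya's trick \cite{Fuk,Abo}. Near $L_{b_0}$ the disks are disjoint and transverse to the fibers. So there is a smooth family of compactly supported diffeomorphisms $\chi_b$, preserving each disk, with $\chi_{b_0}=\mathrm{id}$ and $\chi_b(L_{b_0})=L_b$. Transport the datum by $\chi_b$; it remains tame for $b$ near $b_0$. Fix $\sigma:S\to[0,1]$ which vanishes on the chord end, and equals $1$ near the $L_{b_0}$ side and on the other two ends. The substitution
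\[
u(\zeta)\mapsto\chi_{b_0+\sigma(\zeta)(b-b_0)}(u(\zeta))
\]
identifies the solutions of \eqref{triangle} for $L_{b_0}$ with the solutions of an equation for $L_b$. This equation differs from one of the form \eqref{triangle} by a compactly supported term of size $O(|b-b_0|)$. As we saw above, its count converges in $M_b$ and computes $\Phi_b(z)$.
\end{proof}

\begin{remark}\label{locfinite}
Suppose a series $X$ lies in $M_b$ for all $b$ near $b_0$. An affine function on a simplex is largest at a vertex, and there are finitely many $g_\gamma$ modulo affine functions. So only finitely many terms of $X$ exceed a given order anywhere on a small simplex about $b_0$. Thus, for continuous $H$, the function $\max(|X|,H)$ is locally the maximum of $H$ and finitely many periods. In particular it is continuous.
\end{remark}

\section{Wrapped Floer cohomology from the smooth fibers}

Let $u\in HW^0(D,D')$ be the isomorphism given by the isotopy of Lemma \ref{cocores}, and put $A=HW^0(D,D)$. Unless stated otherwise, chords and principal parts run from $D$ to $D'$.

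\subsection{Vanishing and injectivity}

The element $\Phi_b(z)$ depends on the datum, through wall-crossing. Its size does not.

\begin{lemma}\label{independent}
For a principal part $(H,z)$, the number $\max(|\Phi_b(z)|,H(b))$ is independent of the datum at $b$.
\end{lemma}

\begin{proof}
Let $c$ be the height. Suppose two data at $b_0$ give values $\nu>\nu'$, and pick $t$ between them. By Proposition \ref{fibers}(3) and Remark \ref{locfinite}, the transports of the second datum give values less than $t$ on a neighborhood $U$. Choose a $c$-generic $G\ge H$ with
\[
G>t\text{ on }U,\qquad G(b_0)<\nu,\qquad G>H+c\text{ outside }U.
\]
The first datum shows that the image of $z$ in $HF^0_{(0,c)}(G)$ is nonzero. Let $b$ be the point under a chord of top level in this image. By Proposition \ref{fibers}(2), we have $|\Phi_b(z)|>G(b)$ for every datum at $b$. This is impossible in $U$ by the choice of $U$, and outside $U$ by Proposition \ref{fibers}(1).
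\end{proof}

\begin{proposition}\label{injective}
We have $HW^j(D,D)=0$ for $j<0$. For every $b\in B^\circ$ and every datum, $\Phi_b:A\to\Mat_r(N_b)$ is injective.
\end{proposition}

\begin{proof}
Using $u$, we may work with $HW^*(D,D')$. Any class $a$ has a representative of level less than some $c$. By Lemma \ref{generic} we may take the Hamiltonian to be $c$-generic. By Lemma \ref{index}, all chords of level at most $c$ have nonnegative degree. This proves the first claim.

If $a\ne0$ has degree zero, Proposition \ref{fibers}(2) shows that $\Phi_b(a)\ne0$ for some $b$. The vanishing of $\Phi_b(a)$ does not depend on the datum, by Lemma \ref{independent}. It is an open and closed condition on $b$, by Proposition \ref{fibers}(3). Since $B^\circ$ is connected, it never holds.
\end{proof}

\subsection{Extension across the discriminant}

We now describe the image of the maps $\Phi_b$.

\begin{definition}\label{section}
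A \emph{bounded section} $q$ assigns to each $b\in B^\circ$, and each datum at $b$, an element $q_b\in M_b(D,D')$, subject to the following conditions.
\begin{enumerate}
\item[(S1)] The numbers $|q_b|$ are bounded above.
\item[(S2)] Along the transports of any datum, $q_b$ is given by a single formal series near the starting point.
\item[(S3)] Given two data at $b$ and a real number $t$, there is a principal part $(G,w)$ with $G(b)<t$, such that $q_b\equiv\Phi_b(w)\bmod G(b)$ for both data.
\end{enumerate}
\end{definition}

Condition (S3) says that $q$ respects wall-crossing. Together with Lemma \ref{independent}, applied to $w-z$, it shows that for any principal part $(H,z)$,
\begin{equation}\label{error}
\max\big(|q_b-\Phi_b(z)|,\,H(b)\big)\ \text{ is independent of the datum.}
\end{equation}

\begin{theorem}\label{extension}
For every bounded section $q$ there is a unique $a\in HW^0(D,D')$ with $\Phi_b(a)=q_b$ for all $b$ and all data.
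\end{theorem}

Uniqueness is Proposition \ref{injective}. We will build a cocycle one level at a time, starting from the top.

Choose $c$ with $|q_b|<c$. Fix a $c$-generic Hamiltonian $H\ge0$ for which $c$ is not a level, and with $ZH-H>c+C$ outside $B_1$. Let $\hat H$ be the function on $B_2$ obtained by adding to $H$ a smooth convex function of $\rho$ which vanishes for $\rho\le1$ and tends to infinity as $\rho\to2$. Then $Z\hat H-\hat H\ge ZH-H$. By \eqref{level}, $H$ and $\hat H$ have the same chords of level at most $c$, and these lie over $B_1\cap B^\circ$. We use $\hat H$ only as a test function.

Let $z\in CF^0(H)$ have $\ell(z)<c$. Let $t<c$ be a number which is not a level, with $\ell(dz)<t$. We measure the error of $z$ by
\[
\psi(b)=\max\big(|q_b-\Phi_b(z)|-\hat H(b),\ t\big),\qquad e(z,t)=\sup_{B^\circ}\psi\in[t,c].
\]
By \eqref{error}, $\psi$ is a well defined function on $B^\circ$. By (S2), Proposition \ref{fibers}(3) and Remark \ref{locfinite}, it is locally the maximum of $t$ and finitely many functions $g_\gamma-\hat H$.

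\begin{lemma}\label{leading}
Suppose that $e=e(z,t)>t$. Then $\psi$ attains its supremum, at some $b\in B_1\cap B^\circ$. For any datum at $b$, each leading term of $q_b-\Phi_b(z)$ is a multiple of $\gamma_x$, for a chord $x$ of $H$ of degree zero and level $e$.
\end{lemma}

\begin{proof}
Near the boundary of $B_2$ we have $\psi=t$, so a maximizing sequence accumulates at some $b\in B_2$. If $b\in\Delta$, Lemma \ref{maxprinciple} gives a chord of $\hat H$ of level $e\le c$ over $\Delta$, and there are none. So $b\in B^\circ$ and $\psi(b)=e$.

A leading term $\gamma$ at $b$ also occurs at nearby points, for the transported data. Hence $g_\gamma-\hat H\le\psi\le e$ near $b$, with equality at $b$. By Lemma \ref{index}, $\gamma$ is the class of a chord of $\hat H$ of level $e$. This is a nondegenerate chord of $H$ over $B_1$, and it has degree zero because $H-g_\gamma$ has a minimum there.
\end{proof}

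\begin{lemma}\label{obstruction}
Let $s<c$. Suppose that $\ell(dz)\le s$, and that $e(z,t)=t$ for all $t\in(s,c)$ which are not levels. Then $\ell(dz)<s$.
\end{lemma}

\begin{proof}
Let $y$ be a chord of level $s$, lying over $b_0$. We must show that it does not occur in $dz$. By (S3) and (S2), there are a principal part $(G,w)$, of some height $c'$, and a neighborhood $U\subset B_1\cap B^\circ$ of $b_0$, on which
\[
G<H+s,\qquad q_b\equiv\Phi_b(w)\bmod H(b)+s.
\]
We may assume $G$ is $c'$-generic, and view $w$ as a cochain with $\ell(dw)<0$. Choose $H'\ge H$ as in Section \ref{filtration}(b), equal to $H$ near $b_0$, and so large outside $U$ that there
\[
H'+s>\max(H+c,\ G+c').
\]
Then $H'+s\ge G$ everywhere. By Lemma \ref{generic} we may take $H'$ to be $\max(c,c'+s)$-generic. Continue both cochains to $H'$, and put $p=\kappa z-\kappa w$. We have $\ell(\kappa\,dw)<s$, so $\ell(dp)\le s$.

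We claim that $\ell(p)\le s$. Otherwise, pick $t\in(s,\ell(p))$ close to $s$. By Proposition \ref{fibers}(2) there is a point $b$ with $|\Phi_b(p)|>H'(b)+t$ for every datum. If $b\in U$, this contradicts the fact that $\Phi_b(z)$ and $\Phi_b(w)$ both agree with $q_b$ modulo $H(b)+t$. If $b\notin U$, it contradicts the bounds $|\Phi_b(z)|\le H(b)+c$ and $|\Phi_b(w)|\le G(b)+c'$.

The differential strictly lowers the level, so $\ell(dp)<s$. Hence $\kappa\,dz=dp+\kappa\,dw$ has level less than $s$. By Section \ref{filtration}(b), the coefficient of $y$ in $dz$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
Let $s_1>\dots>s_m$ be the levels of $H$ below $c$, and put $s_{m+1}=-\infty$. We show by induction on $j$ that there is a cochain $z$ with $\ell(dz)\le s_j$, and with $e(z,t)=t$ for all $t\in(s_j,c)$ which are not levels. For $j=1$ we may take $z=0$, since by Lemma \ref{leading} a value $e(0,t)>t$ would be a level.

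Given $z$ for the index $j$, Lemma \ref{obstruction} shows that $\ell(dz)\le s_{j+1}$. Fix a datum at each point $b$ lying under a chord $x$ of degree zero and level $s_j$. By Proposition \ref{fibers}(2), adding $x$ to $z$ changes the coefficient of $\gamma_x$ in $q_b-\Phi_b(z)$ by $\pm1$, and does not change the corresponding coefficient for any other such chord. So by adding a combination of these chords we make all these coefficients vanish. This preserves the bound $\ell(dz)\le s_{j+1}$, and the values of $e(z,t)$ for $t>s_j$.

Now let $s_{j+1}<t<s_j$. We have $e(z,t)\le s_j$, as $e$ is monotone in $t$. If $e(z,t)>t$, then by Lemma \ref{leading} it equals $s_j$, and one of the coefficients just removed is nonzero. So $e(z,t)=t$, which completes the induction.

For $j=m+1$, the cochain $z$ is closed, and $|q_b-\Phi_b(z)|\le\hat H(b)+t$ for arbitrarily negative $t$. Thus $\Phi_b(z)=q_b$.
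\end{proof}

\subsection{Characteristic polynomials}

To apply Theorem \ref{extension} to a trace, we need to know that traces respect wall-crossing. We will show that a change of datum acts by a ring automorphism of $M_b$. The first step is to improve the precision of a principal part at one point.

\begin{lemma}\label{refine}
Let $(H,z)$ be a principal part of height $c$ between $D$ and $D'$, in either direction. Let $b\in B^\circ$ and $\epsilon>0$. There is a principal part $(H',z')$ of height $c+1$, with $H'(b)<H(b)-1+\epsilon$, such that $\Phi_b(z')\equiv\Phi_b(z)\bmod H(b)+\epsilon$ for every datum.
\end{lemma}

\begin{proof}
Take a small affine ball $U$ about $b$, and a function $0\le\beta\le1$ with compact support in $U$ and $\beta(b)=1$. Choose $G\ge H$ with $G(b)<H(b)+\epsilon$, so convex on $U$ that $G-t\beta-g_\gamma$ has positive Hessian for all $\gamma$ and all $t\in[0,1]$. This is possible since there are finitely many $g_\gamma$ modulo affine functions. The chords of $G_t=G-t\beta$ over $U$ are then nondegenerate of degree zero, and their levels are less than some $c'>c+1$. By Lemma \ref{generic} we may assume that $G$ is $(c'+1)$-generic, and that $0$ and $c'$ are not levels of $G$.

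Along the family $G_t$, the level of a chord has derivative $\beta\ge0$. So no chord crosses level $c'$, and only chords of degree zero cross level $0$. By Section \ref{filtration}(d), the map
\[
HF^0_{(0,c')}(G_1)\to HF^0_{(0,c')}(G)
\]
is onto. Let $z'$ lift the image of $z$, and put $H'=G_1$. We have $G_1\le G\le G_1+1$, and the composite continuation map just discards the chords of level below $1$. As $z$ has height $c$, it follows that $z'$ has height $c+1$.
\end{proof}

\begin{proposition}\label{wall}
Let $\Phi,\Phi'$ be the maps attached to two data at $b$. There is a ring automorphism $\alpha$ of $M_b$, preserving the blocks, with $\alpha\Phi=\Phi'$ on $HW^0$. For every $X\in M_b(D,D')$ and $t\in\R$, there is a principal part $(G,w)$ with $G(b)<t$ such that
\[
X\equiv\Phi(w)\quad\text{and}\quad\alpha(X)\equiv\Phi'(w)\mod G(b).
\]
\end{proposition}

\begin{proof}
Let $X,X'$ lie in the same block. Call the pair $(X,X')$ \emph{approximable} if there are principal parts $(H_j,z_j)$, of heights $c_j$, such that
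\[
H_j(b)\to-\infty,\qquad\sup_j\,(H_j(b)+c_j)<\infty,\qquad(X,X')\equiv(\Phi z_j,\Phi'z_j)\bmod H_j(b).
\]
The pair $(\Phi a,\Phi'a)$ is approximable for each $a\in HW^0$. Sums of approximable pairs are approximable, and by \eqref{product} so are products. Let $\cG\subset M_b\times M_b$ be the closure of the ring they span.

On the block $(D,D')$ of $\cG$ we have $|X|=|X'|$, by Lemma \ref{independent}. Multiplication by the images of $u$ and $u^{-1}$ moves any block to this one. Hence $|X|$ and $|X'|$ differ by a bounded amount on $\cG$. Both projections $\cG\to M_b$ are therefore injective with closed image.

We claim their images are dense. Let $\gamma$ run between $D$ and $D'$, in either direction. Choose a generic Hamiltonian $H$ for which $H-g_\gamma$ has a nondegenerate minimum at $b$, with chord $x$. Add a constant so that $\ell(x)=\delta>0>\ell(dx)$. By Proposition \ref{fibers}(2), $\Phi(x)$ and $\Phi'(x)$ are $\pm\gamma$ plus terms of lower order. Apply Lemma \ref{refine} repeatedly, with losses $\epsilon_j$ summing to less than $\delta$. In the limit we obtain an approximable pair, each of whose entries is $\pm\gamma$ plus terms of lower order.

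Every path class is a concatenation of members of a fixed finite set of such $\gamma$. For these, let $\delta'>0$ bound from below the gap between the leading term and the rest. Taking products, for every path class $\gamma$ we find an element of $\cG$ whose entries are $\pm\gamma$ modulo $g_\gamma(b)-\delta'$. Density follows by successive approximation.

So $\cG$ is the graph of a ring automorphism $\alpha$. The last assertion holds because approximable pairs are dense in each block of $\cG$.
\end{proof}

\begin{theorem}\label{traces}
Let $a\in A$. Each coefficient of the characteristic polynomial of $\Phi_b(a)\in\Mat_r(N_b)$, viewed as a scalar matrix, lies in $\Phi_b(A)$.
\end{theorem}

\begin{proof}
For each point and datum, let $f_b\in N_b$ be the $j$th coefficient, and put $q_b=f_b\Phi_b(u)$. We check that $q$ is a bounded section. We have $|f_b|\le j|\Phi_b(a)|$, so (S1) follows from Proposition \ref{fibers}(1). Condition (S2) follows from Proposition \ref{fibers}(3). An automorphism of $\Mat_r(N_b)$ preserves the scalars and commutes with taking characteristic polynomials. So the automorphism of Proposition \ref{wall} carries the value of $q_b$ for one datum to its value for the other, and that proposition gives (S3).

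By Theorem \ref{extension}, $q_b=\Phi_b(a')$ for some $a'\in HW^0(D,D')$. The composite of $a'$ with $u^{-1}$ is an element of $A$ mapping to $f_b$.
\end{proof}

\section{The perverse heart}

\subsection{Microsheaves on the central fiber}

We use the comparison theorem \cite[Thm.~1.4]{GPS3}, in the form recalled in \cite[App.~B]{CKNS}. It gives an equivalence $\Fuk(W)^{op}\simeq\msh_\Lambda(\Lambda)^c$, which takes the canonically graded disk $D_i$ to an object $P_i$ corepresenting $\omega_i$, up to a shift independent of $i$. We absorb this shift. The microstalks are jointly conservative, so $P=\bigoplus P_i$ is a compact generator.

\begin{proposition}\label{connective}
We have $HW^j(D,D)=0$ for $j>0$.
\end{proposition}

\begin{proof}
We must show that the microstalks of $P_i$ lie in nonpositive degrees. Put $\cC=\msh_\Lambda(\Lambda)$. Let $\cC'$ be the category of microsheaves on the complex symplectization of $W\times\C$ with support in $\Lambda\times\{0\}\times\C^*$. By \cite[Thm.~1.5 and Sec.~6.3]{CKNS}, $\cC'$ has a $t$-structure for which the normalized microstalks are exact.

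Locally over $\C^*$, the change of variables in \cite[Sec.~5.3]{CKNS} identifies the symplectization with $W\times T^*\C^*$. So $\cC'$ is the category of sections of a local system of categories on $\C^*$, with fiber $\cC$ and some monodromy $T$. The restriction $\mathrm{res}:\cC'\to\cC$ has a left adjoint $\mathrm{ind}$, and $\mathrm{res}\circ\mathrm{ind}=\bigoplus_{m\in\mathbb{Z}}T^m$.

The object $Q=\mathrm{ind}\,P_i$ corepresents the exact functor $\omega_i\circ\mathrm{res}$. Therefore the map $Q\to\tau^{>0}Q$ is zero, and $Q\in\cC'^{\le0}$. The microstalks of $\mathrm{res}\,Q$ thus lie in nonpositive degrees, and $P_i$ is one of its summands.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Propositions \ref{injective} and \ref{connective}, the derived endomorphisms of $P$ are concentrated in degree zero. So $\RHom(P,-)=\bigoplus\omega_i$ is an equivalence from $\msh_\Lambda(\Lambda)$ to $\cD(A)$. It identifies $\omega_i$ with multiplication by the unit $e_i$ of $D_i$, and hence perverse microsheaves with modules. The embedding in matrices is $\Phi_b$, and $\Phi_b(e_i)$ has rank $\#(D_i\cap L_b)=m_i$.

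Next, $A$ is finitely generated. Indeed, up to deformation $W$ admits a Lefschetz fibration \cite{GP}. So $\Fuk(W)$ is the quotient of a proper category with a full exceptional collection by finitely many objects \cite[Cor.~1.17, Thm.~1.20]{GPS2}. Such a quotient is of finite type \cite[Sec.~2]{Ef}, so $A$ is a homotopically finitely presented dg algebra \cite[Cor.~2.12]{TV}. Its identity map therefore factors through one of its finitely generated subalgebras.

By Theorem \ref{traces}, $A$ contains the coefficients of the characteristic polynomials of its elements, and they are central. Let $R_0$ be generated by these coefficients, for the words of length at most $2r$ in a finite set of generators. These words are integral over $R_0$, by Cayley--Hamilton, and $A$ satisfies the standard identity of degree $2r$. By Shirshov's theorem \cite[Sec.~13.8]{MR}, $A$ is a finite $R_0$-module. Hence so is its center.
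\end{proof}

\subsection{The mirror}

From now on $k$ is algebraically closed of characteristic zero. We use two further results about Weinstein manifolds.

First, the wrapped Fukaya category is smooth and Calabi--Yau, of dimension half the real dimension, and its Hochschild cohomology is symplectic cohomology \cite{Gan,CDGG}. For us this says that $A$ is a perfect bimodule, and that
\begin{equation}\label{cy}
\RHom_{A\otimes A^{op}}(A,A\otimes A^{op})\simeq A[-2n],\qquad SH^*(W)\cong HH^*(A).
\end{equation}

Second, over the Novikov field, one may adjoin to $\Fuk(W)$ the nonexact Lagrangians which bound no disks for some compatible almost complex structure. By \cite[Thm.~6]{She}, this does not enlarge the category.

\begin{lemma}\label{prime}
The ring $A$ is prime and homologically homogeneous of dimension $2n$. Its ring of fractions is a central simple algebra of degree $r$.
\end{lemma}

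\begin{proof}
By \eqref{cy}, the global dimension of $A$ is at most $2n$. A simple module $S$ is finite dimensional, by Theorem \ref{thm1}, and \eqref{cy} gives $\Ext^{2n}_A(S,A)\cong S^*\ne0$. So all simple modules have projective dimension $2n$; this is homological homogeneity. By \cite[Sec.~5]{BH}, $A$ is a finite product of prime rings.

Choose $b$ so that Lemma \ref{nodisks} gives a compatible almost complex structure, and let $K$ be the fraction field of $N_b$. Recall that $R_0\subset N_b$. The algebra $A\otimes_{R_0}\mathrm{Frac}(R_0)$ is semiprime and finite dimensional, so semisimple. In characteristic zero this survives extension of scalars. Hence the $K$-span $AK\subset\Mat_r(K)$ is semisimple.

Specialize $N_b$ to the Novikov field by $\gamma\mapsto T^{-g_\gamma(b)}$. The module $N_b^r$ becomes the Floer cohomology of $L_b$ with $D$. Since $L_b$ lies in the category generated by $D$, the endomorphisms of this module are $HF^0(L_b,L_b)=H^0(L_b)$, which has rank one. The rank of a commutant cannot drop under specialization, so the commutant of $AK$ is $K$. Thus $AK=\Mat_r(K)$, and the lemma follows.
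\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The center of a prime affine homologically homogeneous algebra in characteristic zero is a normal domain of the same dimension, with rational singularities, and the algebra is Cohen--Macaulay over it \cite[Thms.~1.1, 2.3]{SVdB}. This applies to $A$ and $R$. By \eqref{cy} the rigid dualizing complex of $A$ is $A[2n]$ \cite[Sec.~8]{VdB1}. It is also $\Hom_R(A,\omega_R)[2n]$ \cite[Sec.~2]{SVdB}. So
\begin{equation}\label{symmetric}
A\cong\Hom_R(A,\omega_R)\quad\text{as bimodules.}
\end{equation}

Pass to the strict henselization of $R$ at a prime of height one. There $A$ becomes a hereditary order in a matrix algebra, so it is the stabilizer of a chain of lattices, of some period $p$. If $\mathfrak{r}$ is its radical, then $\mathfrak{r}^p$ is generated by a uniformizer, and the dual bimodule is $\mathfrak{r}^{1-p}$. By \eqref{symmetric} the latter is generated by a central element. This forces $p$ to divide $p-1$, so $p=1$. Thus $A$ is Azumaya in codimension one. Taking central elements in \eqref{symmetric} trivializes $\omega_R$ on the Azumaya locus, hence everywhere by normality. This proves (1), and shows that $A$ is a twisted noncommutative crepant resolution.

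As $A$ is noetherian of finite global dimension, its perfect complexes form the bounded derived category of finitely generated modules. This gives the equivalence in (2). The index of the ring of fractions of $A$ divides the rank $m_i$ of each $e_i$. So if $\gcd(m_i)=1$, then $A$ is a maximal order in a matrix algebra, and hence the endomorphism ring of a reflexive module.

The Azumaya locus is smooth, because $A$ has finite global dimension. Conversely, on the smooth locus the Cohen--Macaulay module $A$ is locally free. There the map $A\otimes_RA^{op}\to\End_R(A)$ is a map between vector bundles which is invertible in codimension one, so it is invertible. By the Artin--Procesi theorem \cite[Sec.~13.7]{MR}, the closed points of the Azumaya locus correspond to the simple modules of dimension $r$.

Finally, $e_iAe_i$ embeds in $\Mat_{m_i}(N_b)$, so its simple modules have dimension at most $m_i$. If $S$ is a simple $A$-module, then $e_iS$ is simple or zero over $e_iAe_i$, and so
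\begin{equation}\label{bound}
\dim e_iS\le m_i.
\end{equation}
Hence $S$ has dimension $r$ exactly when its characteristic cycle is $[\Lambda]$. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The bound is \eqref{bound}. Every closed point of $\cM$ supports a simple module, so the criterion for smoothness follows from Theorem \ref{thm2}(3). When it holds, let $\beta$ be the class of $A$. Its order divides the index of $A$ at the generic point, since the Brauer group of a smooth variety injects into that of its function field. We saw that this index divides each $m_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By \eqref{cy}, $SH^0(W)$ is the center of $A$. Since $A$ is a perfect bimodule and is finite over the noetherian ring $R$, its Hochschild cohomology is finite over $R$. The same is true of the Ext groups between any two perfect complexes of $A$-modules.
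\end{proof}

\end{document}
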